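\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\bL}{\bar{\Lambda}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\ALH}{\mathrm{ALH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Aut}{Aut}
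\DeclareMathOperator{\Pic}{Pic}

\title{Period domains for orbifold gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the period maps of $\ALH^*$, $\ALG$ and $\ALG^*$ gravitational instantons across the walls defined by $(-2)$-classes. For a fixed end, every point of the affine space of periods is realized by exactly one marked hyperk\"ahler orbifold, and the vanishing roots determine its singularities. The unmarked moduli space, with its Gromov--Hausdorff topology, is homeomorphic to an explicit flat orbifold. Existence is proved for all six types of ends at once, by a flow along $L^2$ harmonic forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gravitational instanton is a complete, non-compact, non-flat hyperk\"ahler $4$-manifold with square integrable curvature. By Sun--Zhang \cite{SZ}, its end is of type ALE, ALF, ALG, $\ALG^*$, ALH or $\ALH^*$. These spaces occur as rescaled limits of hyperk\"ahler metrics on the K3 surface. Such limits can have orbifold points, so a classification suited to degenerations should include orbifolds.

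The basic invariants are the \emph{periods}, the cohomology classes of the three K\"ahler forms. Torelli theorems are due to Collins--Jacob--Lin \cite{CJL} for $\ALH^*$, and to Chen--Viaclovsky--Zhang \cite{CVZ} for $\ALG^*$ and for $\ALG$ of order $2$. Lee--Lin \cite{LL} proved for these three types that the period map is onto the complement of the \emph{walls}, where all three periods of some $(-2)$-class vanish. The $\ALG$ case was also proved in \cite{CVZ}. Three questions remain.
\begin{enumerate}
\item Is each point of a wall the period of an orbifold, as a footnote in \cite{LL} anticipates, and is that orbifold unique?
\item Does every hyperk\"ahler orbifold with the given end arise in this way?
\item Do the metrics depend continuously on the periods, and what is the moduli space when the marking is forgotten?
\end{enumerate}
For K3 surfaces the corresponding picture is due to Kobayashi--Todorov \cite{KT} and Anderson \cite{An3}. In the ALE case the orbifolds appear in Kronheimer's construction \cite{Kr}.

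We answer these questions for $\ALH^*$, $\ALG$ and $\ALG^*$ ends. The ends and period maps are defined in \S\ref{sec:domains}. In \S\ref{subsec:desing} we desingularize an arbitrary orbifold. In \S\ref{subsec:flow} we lift a path of periods to a path of hyperk\"ahler triples whose velocity consists of $L^2$ harmonic forms. This flow fixes the volume form, and the $L^2$ norm of its velocity is topological. The main step, in \S\ref{subsec:estimates}, deduces from these two facts that no curvature escapes to infinity along a path of finite length. Compactness and surjectivity follow in \S\ref{subsec:compact}. Uniqueness is proved in \S\ref{subsec:torelli}, the monodromy is computed in \S\ref{subsec:mono}, and the moduli space is identified in \S\ref{subsec:homeo}. Appendix~\ref{app} treats the $\ALG$ ends of order less than $2$. The results are as follows.

\begin{thm}[= Theorem \ref{main}]\label{intro1}
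Fix an end of type $\ALH^*$, $\ALG$ or $\ALG^*$. The period map is a bijection from marked hyperk\"ahler orbifolds with this end onto the whole affine space of periods, walls included. The singularities are given by the root system of $(-2)$-classes with zero periods. The unmarked moduli space is homeomorphic to
\[
\Hom(\bL,\R^3/L)/\sW'.
\]
Here $\bL$ is the definite quotient of the second homology, $L$ is the group of periods of the end, and $\sW'$ is an explicit extension of the Weyl group of index at most $3$.
\end{thm}

\begin{thm}[= Theorem \ref{surj}]\label{intro2}
Let $X$ be a complete non-compact hyperk\"ahler $4$-orbifold with finitely many singular points and $L^2$ curvature, other than a flat manifold. Then $X$ has one of the six types of ends. Every triple of classes on its minimal resolution with the same periods at infinity is realized by an orbifold asymptotic to $X$.
\end{thm}

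We do not use the surjectivity theorem of \cite{LL}, which is recovered from Theorem~\ref{intro2}. For uniqueness we do use the smooth Torelli theorems, and we claim it only for the three types in Theorem~\ref{intro1}.

Smooth $\ALG$ and $\ALG^*$ instantons have recently been realized as Hitchin moduli spaces; see Fredrickson--Mazzeo--Swoboda--Weiss \cite{FMSW} and Cao \cite{Cao}. Biquard--Minerbe \cite{BM} desingularized certain explicit quotient orbifolds. Our gluing uses definite triples, as in Donaldson \cite{Do} and Foscolo \cite{Fo}. The idea of proving surjectivity by deformation and compactness comes from the work of Anderson \cite{An3} and Liu \cite{Liu} on K3 surfaces. The new difficulty here is the control of the end.

\section{Period domains of orbifold gravitational instantons}\label{sec:domains}

\subsection{Orbifolds and their periods}

An \emph{orbifold instanton} is a connected orbifold $X$ as in Theorem~\ref{intro2}, with its triple $\omega=(\omega_1,\omega_2,\omega_3)$. Thus $\omega_i\wedge\omega_j=2\delta_{ij}\,\mathrm{dvol}$, and we put $\Omega=\omega_2+i\omega_3$. Isomorphisms preserve the triple. We write $X_j\to X$ for pointed Gromov--Hausdorff convergence, for some choice of base points, with smooth convergence of the triples on the regular part.

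Fix $o\in X$ and put $r=1+d(o,\cdot)$ and $V(x)=\Vol B(o,r(x))$. A tensor is $O'(f)$ if its $k$th derivative is $O(r^{-k}f)$ at infinity for every $k$. The $\eps$-regularity theorem of Cheeger--Tian \cite{CT} and volume comparison give
\begin{equation}\label{basic}
\Rm=O'(r^{-2}),\qquad \Vol B(x,r/2)\geq cV,\qquad V\geq cr .
\end{equation}

Let $\pi\colon\tilde X\to X$ be the minimal resolution for the first complex structure, and let $\Lambda=\mathrm H_2(\tilde X,\Z)/\text{torsion}$. The periods of $X$ are $[\omega]\in\Hom(\Lambda,\R^3)$, pulled back by $\pi$. We shall see in \S\ref{sec:constructions} that $\Lambda$ is negative semidefinite and that $X$ has one of the six ends. The radical $\Lambda_0$ of $\Lambda$ is rationally spanned by cycles in the end. In each of the six models, $[\omega]$ maps $\Lambda_0$ isomorphically onto a discrete subgroup $L\subset\R^3$. Its rank is $0$ for ALE and ALF, $1$ for $\ALG$ and $\ALG^*$, $2$ for $\ALH^*$, and $3$ for $\ALH$.

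Put $\bL=\Lambda/\Lambda_0$. A \emph{root} is a class of square $-2$, and $\sW\subset \mathrm O(\bL)$ is the group generated by reflections in roots. Define
\[
\cA=\{p\in\Hom(\Lambda,\R^3): p=[\omega]\text{ on }\Lambda_0\},\qquad
R_p=\{\text{roots }\delta\in\Lambda:p(\delta)=0\}.
\]
The intersection form makes $\cA$ a Euclidean affine space over $\Hom(\bL,\R^3)$. Let $G$ be the group of isometries of $\Lambda$ that fix $\Lambda_0$ pointwise. Its finite index subgroup $\Hom(\bL,\Lambda_0)$ acts on $\cA$ by the translations $\Hom(\bL,L)$. So $G$ acts faithfully, isometrically and properly discontinuously.

The walls $\{p(\delta)=0\}$ are locally finite and have codimension $3$. Let $\cA^\circ$ be their complement. Any $p,q\in\cA^\circ$ are joined in $\cA^\circ$ by a polygonal path of length at most $2|p-q|$.

\subsection{Model ends}

The $\ALH^*$ models are given by the Calabi ansatz of degree $d\leq 9$ over an elliptic curve \cite[\S2.3]{LL}. In degree $8$ there are two diffeomorphism types, written $d=8$ and $d=8'$. We regard this choice as part of the model.

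The $\ALG$ and $\ALG^*$ models \cite[\S2]{CVZ} are torus bundles over the end of a cone of angle $2\pi\beta$ with coordinate $u$. The monodromy $M$ satisfies $\det(M-1)\neq0$. In flat fibre coordinates $\theta_1,\theta_2\in\R/\Z$ the model triple $\omega^{\mathrm{mod}}$ is
\begin{equation}\label{sf}
\omega_1=h+a\,d\theta_1\wedge d\theta_2,\qquad \Omega=dZ_1\wedge d\theta_1+dZ_2\wedge d\theta_2 .
\end{equation}
Here $a>0$ is constant, and the $2$-form $h$ on the base is determined by $2\omega_1^2=\Omega\wedge\bar\Omega$. For $\ALG^*$ we have $\beta=1/2$, $Z_1=u$ and $Z_2=c_1u\log u+c_2u$ with $c_1\neq0$. For $\ALG$ the model is flat and $\Omega=du\wedge dv$, where $v$ is a linear coordinate on a fixed elliptic curve $E$.

When $\beta>1/2$, that is, for the types $\mathrm{II}^*,\mathrm{III}^*,\mathrm{IV}^*$, there is a complex parameter that the periods do not detect \cite{CC3,CV}. We include it in the end. Let $m=1/\beta-1\in\{1/5,1/3,1/2\}$. For $b\in\C$ define $Z$ and $W$ by
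\[
\arg Z=\arg u,\qquad W=bZ^m,\qquad |Z|^2-m|W|^2=|u|^2 .
\]
Then
\begin{equation}\label{modelb}
\omega_1=\tfrac i2(du\wedge d\bar u+dv\wedge d\bar v),\qquad \Omega=dZ\wedge dv+dW\wedge d\bar v
\end{equation}
is a hyperk\"ahler triple $\omega^b=\omega^{\mathrm{mod}}+O'(r^{m-1})$ of the form \eqref{sf}. The automorphisms of the flat model are the maps
\begin{equation}\label{aut}
(u,v)\mapsto(e^{i\varphi}u,e^{-i\varphi}v+v_0),\qquad e^{i\varphi}\in\Aut(E),\quad Mv_0=v_0 .
\end{equation}
They pull $\omega^b$ back to $\omega^{b'}$ with $b'=e^{i\varphi/\beta}b$. For $\beta\leq1/2$ we set $b=0$ and $\omega^0=\omega^{\mathrm{mod}}$.

A \emph{model end} $\fE$ is an $\ALH^*$ model or one of the $\omega^b$. An orbifold \emph{has end $\fE$} if, in some chart at infinity, its triple differs from that of $\fE$ by $O'(r^{-n})$. Here $n>0$ is arbitrary for $\ALH^*$, and $n=1$ otherwise. The next lemma shows that every $\ALG$ or $\ALG^*$ orbifold has such an end. It is a variant of the order improvements in \cite{CC2,CVZ2}.

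\begin{lem}\label{normal}
Let $\omega=\omega^{\mathrm{mod}}+O'(r^{-n})$, $n>0$, be hyperk\"ahler on an $\ALG$ or $\ALG^*$ end. After an isotopy, $\omega=\omega^b+O'(r^{-2})$ for some $b$. If $\beta>1/2$ and initially $\omega=\omega^{b'}+O'(r^{-n'})$ with $n'>1-m$, then $b=b'$.
\end{lem}

\begin{proof}
Take $n<1$, and decrease it slightly when needed to absorb logarithms. The fibres have diameter $O(\log r)$ and each derivative gains a factor $r^{-1}$. So $\omega$ agrees with its average over fibre translations up to an error that is $O'(r^{-k})$ for every $k$. We ignore such errors. A closed invariant form can be written as
\[
h+c\,d\theta_1\wedge d\theta_2+d\phi_1\wedge d\theta_1+d\phi_2\wedge d\theta_2
\]
with $c$ constant. Since $M-1$ is invertible, there is a unique equivariant choice of $(\phi_1,\phi_2)$. For our triple, $c=(a,0,0)$, and the $\phi_k$ differ from those of the model by $O'(r^{1-n})$.

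The new coordinates $\theta_1+\phi_2/a$ and $\theta_2-\phi_1/a$ remove the mixed terms of $\omega_1$. Then $\omega_1\wedge\Omega=0$ puts the triple in the form \eqref{sf}, and $\Omega^2=0$ says that $dZ_1\wedge dZ_2=0$.

In the $\ALG^*$ case take $Z_1$ as the new coordinate $u$. The function $Z_2-c_1u\log u-c_2u$ is odd, holomorphic and $o(|u|)$, hence $O'(|u|^{-1})$. The norms of $du\wedge d\theta_2$ and $du\wedge d\bar u$ are comparable to $1/\log|u|$, and $r^2$ is comparable to $|u|^2\log|u|$. So the error in the triple is $O'(r^{-2})$.

In the $\ALG$ case write $\Omega=dZ\wedge dv+dW\wedge d\bar v$ and take $Z$ as a coordinate. The product $ZW$ is a single-valued holomorphic function of $Z^{1/\beta}$ and is $o(r^2)$. Thus $W=bZ^{1/\beta-1}+O'(r^{-1})$, with $b=0$ if $\beta\leq1/2$. Defining $u$ from $Z$ as above gives the claim. Finally, an error $O'(r^{-n'})$ changes $Z$ and $W$ by $o(r^m)$, so it does not change $b$.
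\end{proof}

\subsection{Smooth gravitational instantons}

We use the following known results.

\begin{thm}\label{known}
For smooth instantons of type $\ALH^*$, $\ALG$ or $\ALG^*$ the following hold.
\begin{enumerate}
\item[(a)] An $\ALH^*$ instanton is $Y\setminus D$, where $Y$ is a weak del Pezzo surface, $D$ is the elliptic curve of the model, and $\Omega$ has a simple pole along $D$ \cite{HSVZ}. An $\ALG$ or $\ALG^*$ instanton is the complement of a fibre $D$ in a rational elliptic surface $Y$, whose fibration is asymptotic to $u^{1/\beta}$ \cite{CC3,CV}.
\item[(b)] Two $\ALG$ instantons with the same $\omega^{\mathrm{mod}}$ are diffeomorphic by a map which, in given charts at infinity, is an automorphism of $\omega^{\mathrm{mod}}$. The same holds for $\ALG^*$ charts of order $2$ \cite[Theorems C, E]{CV}.
\item[(c)] Two $\ALH^*$ triples on one manifold with the same periods are isomorphic \cite{CJL}. Two $\ALG$ or $\ALG^*$ triples with the same periods, both equal to $\omega^{\mathrm{mod}}+O'(r^{-2})$ in one chart, are isomorphic by a map acting trivially on $\Lambda$ \cite[Theorems 1.5, 1.10]{CVZ}.
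\item[(d)] The periods lie in $\cA^\circ$.
\end{enumerate}
\end{thm}

For (d) see \cite[Theorems 1.7, 1.12]{CVZ} and \cite[Theorem F]{CV}. In the $\ALH^*$ case, a root with zero $\Omega$-period gives a line bundle on $Y$ that is trivial on $D$ \cite[Appendix A]{LL}. By Riemann--Roch this bundle or its dual has a section. The zero divisor lies in $X$, and $\omega_1$ is positive on it.

By (a), $\bL=K_Y^\perp$ for $\ALH^*$. In the other cases $-\bL$ is given by the following table, where $D_3=A_3$, $D_2=2A_1$, $D_1=\langle4\rangle$ and $D_0=0$.
\[
\begin{array}{c|ccccccc}
D&\mathrm{II}&\mathrm{III}&\mathrm{IV}&\mathrm I_\nu^*\ (0\leq\nu\leq4)&\mathrm{IV}^*&\mathrm{III}^*&\mathrm{II}^*\\ \hline
-\bL&E_8&E_7&E_6&D_{4-\nu}&A_2&A_1&0
\end{array}
\]
Let $N$ denote a cross-section of the end.

\begin{lem}\label{extend}
On a smooth $\ALG$ or $\ALG^*$ instanton, translation by a section of $Y$ can be modified on the end so that it becomes fibre translation by a fixed point of $M$. In the $\ALG$ case, fibrewise inversion can be modified so that it becomes a map \eqref{aut} with $\varphi=\pi$.
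\end{lem}

\begin{proof}
These maps preserve each fibre, hence a hypersurface isotopic to $N$. On $\pi_1(N)=\Z^2\rtimes_M\Z$ they act by $\pm1$ on $\Z^2$ and trivially on the quotient. Modulo conjugation by $\Z^2$, the automorphisms with a given sign form a torsor under $\operatorname{coker}(M-1)$. This is the group of fixed points of $M$ on the torus, so the stated model maps realize all of them. Homotopic diffeomorphisms of the Haken manifold $N$ are isotopic \cite{Wa}.
\end{proof}

\subsection{Markings and the period map}

Fix a smooth reference instanton $(X_\fr,\omega_\fr)$ with end $\fE$, and use it to define $\Lambda$ and $\cA$.

\begin{defn}
A \emph{marking} of an orbifold instanton with end $\fE$ is an orientation-preserving diffeomorphism $\mu\colon X_\fr\to\tilde X$ with $\mu^*[\omega]\in\cA$. For $\ALG$ and $\ALG^*$ we also require $\mu^*\omega-\omega_\fr=O'(r^{-1})$. An \emph{isomorphism of marked orbifolds} is an isomorphism that matches the markings on homology, up to the group generated by reflections in the exceptional curves.
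\end{defn}

\begin{lem}\label{markings}
Every orbifold instanton with end $\fE$ has a marking.
\end{lem}

\begin{proof}
By Proposition~\ref{desing} below we may assume that it is smooth.

For $\ALH^*$, let $\mathcal T=\Pic^3(D)\times D^{9-d}$. A point of $\mathcal T$ embeds $D$ in $\mathbf P^2$ and prescribes successive blow-ups on $D$. For $d=8'$ we use two points and then contract the line through them. This is a smooth connected family containing all the pairs $(Y,D)$ of the given type. Fix the residue of $\Omega$. Parallel transport in the family then gives a marking.

For $\ALG$ and $\ALG^*$ use Lemma~\ref{normal} and Theorem~\ref{known}(b). If $b\neq0$, the resulting map may multiply $b$ by some $e^{i\varphi/\beta}$. For $\beta>1/2$ the angle $\pi$ generates all the angles in \eqref{aut} modulo $2\pi\beta$. So a power of the inversion in Lemma~\ref{extend} corrects this.
\end{proof}

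Let $\fM(\fE)$ be the set of isomorphism classes of orbifold instantons with end $\fE$, with the convergence defined above. Put $\sW'=\sW$, with two exceptions.
\begin{itemize}
\item For type $\mathrm{IV}$, and for type $\mathrm{IV}^*$ with $b=0$, put $\sW'=\sW\times\{\pm1\}$.
\item For type $\mathrm I_0^*$, let $\sW'/\sW$ be the image of $\Aut(E)$ in $\Aut(E[2])=S_3=\mathrm O(D_4)/\sW$.
\end{itemize}

\begin{thm}\label{main}
Let $\fE$ be a model end of type $\ALH^*$, $\ALG$ or $\ALG^*$.
\begin{enumerate}
\item For every $p\in\cA$ there is a marked orbifold instanton $X_p$ with end $\fE$ and periods $p$. It is unique up to isomorphism.
\item The singular points of $X_p$ correspond bijectively to the irreducible components of $R_p$, with the same ADE types.
\item The map $p\mapsto X_p$ induces a homeomorphism $\Hom(\bL,\R^3/L)/\sW'\to\fM(\fE)$.
\end{enumerate}
\end{thm}

\section{Constructions of hyperk\"ahler triples}\label{sec:constructions}

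In \S\S\ref{sec:constructions}--\ref{sec:surj} the type of the end is arbitrary.

\subsection{Closed $L^2$ forms}

On a complete oriented Riemannian $4$-orbifold, let $\cB$ be the $L^2$ closure of the differentials of compactly supported $1$-forms. It depends only on the quasi-isometry class of the metric. If $\xi\in\cB$ and $\zeta\in L^2$ is closed, then $\int\xi\wedge\zeta=0$. Hence $\xi$ has zero periods and $\|\xi^+\|_{L^2}=\|\xi^-\|_{L^2}$ (compare \cite{DS}).

The map $\xi\mapsto\xi^+$ on $\cB$ therefore has closed range. Its cokernel consists of the closed self-dual $L^2$ forms. When these all vanish, the map has an inverse
\[
P\colon L^2(\textstyle\bigwedge^+)\to\cB,\qquad\|P\|=\sqrt2 .
\]
This is so on an orbifold instanton. Indeed, such a form is $\sum f_i\omega_i$ with $f_i$ harmonic and $L^2$, so the $f_i$ are constant and hence zero.

For a closed $L^2$ form $\zeta$, the form $\zeta-P\zeta^+$ is anti-self-dual and has the same square integral. Thus $\int\zeta\wedge\zeta\leq0$, and $\Lambda$ is negative semidefinite.

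Any $\kappa\in\Hom(\bL,\R)$ is represented by a closed form $\zeta$ of compact support. Put $\eta_\omega(\kappa)=\zeta-P\zeta^+$. This form is closed and anti-self-dual, it has periods $\kappa$, and
\begin{equation}\label{norm}
\|\eta_\omega(\kappa)\|_{L^2}^2=-\int\zeta\wedge\zeta=|\kappa|^2 .
\end{equation}
In particular it does not depend on $\zeta$.

Suppose that the curvature and its derivatives are bounded at scale $\sigma$ on $B=B(x,\sigma)$. For a Ricci-flat metric, $|\Rm|\leq C\sigma^{-2}$ suffices. A closed $2$-form satisfies $d^*\xi=2d^*\xi^+$. Apply Schauder estimates after lifting by the exponential map. In scale-invariant norms this gives, for $k\geq1$,
\begin{equation}\label{schauder}
\|\xi\|_{C^{k,\alpha}(\frac12B)}\leq C_k\big(\|\xi^+\|_{C^{k,\alpha}(B)}+\Vol(B)^{-1/2}\|\xi\|_{L^2(B)}\big).
\end{equation}
No lower bound on the injectivity radius is needed. Let $\cE^k$ be the space of $L^2$ tensors whose $C^{k,\alpha}$ norms at scale $r/2$ are uniformly bounded. By \eqref{basic} and \eqref{schauder}, $P$ is bounded on $\cE^k$.

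\subsection{Desingularization}\label{subsec:desing}

\begin{prop}\label{desing}
Let $(X,\omega)$ be an orbifold instanton. For small $\eps>0$ there are gravitational instantons $(\tilde X,\omega_\eps)$ with $\omega_\eps-\omega=O'(V^{-1/2})$. As $\eps\to0$, they converge to $\omega$ in $C^\infty_{\mathrm{loc}}$ off the exceptional set. The periods converge, and so do the volumes of preimages of balls in $X$.
\end{prop}

\begin{proof}
In holomorphic normal coordinates $z$ at a singular point, $\omega$ is the flat triple plus $d\gamma$, where $\nabla^k\gamma=O(|z|^{3-k})$. The resolution of the tangent cone carries an ALE triple \cite{Kr}. Scaled by $\eps^2$, it is the flat triple plus $d\gamma'$, where $\nabla^k\gamma'=O(\eps^4|z|^{-3-k})$. Interpolate between $\gamma$ and $\gamma'$ on $\eps^{2/3}\leq|z|\leq2\eps^{2/3}$.

This gives a closed triple $\hat\omega$ with $\hat\omega_i\wedge\hat\omega_j=2(\delta_{ij}+e_{ij})\upsilon$, where $\upsilon=\frac16\sum\hat\omega_i^2$. The error $e$ has size $O(\eps^{4/3})$, and its support has volume $O(\eps^{8/3})$. We use the metric with volume form $\upsilon$ for which $\hat\omega$ is self-dual.

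Let $\zeta$ be a smooth closed $L^2$ form on $\tilde X$. Up to the differential of a compactly supported form, $\zeta=\zeta_1+\zeta_2$ with closed summands of disjoint support. Here $\zeta_1$ is supported near the exceptional set and $\zeta_2$ vanishes near it. The exceptional lattices are negative definite, and $\zeta_2$ is a form on $X$. Hence $\int\zeta\wedge\zeta\leq0$, and $P$ is defined on $\tilde X$.

Let $\|\cdot\|$ be the sum of $\eps^{-2}\|\cdot\|_{L^2}$ and the uniform $C^{1,\alpha}$ norm at scale $\eps r$. Balls of that radius have volume at least $c\eps^4$. By \eqref{schauder}, $P$ is bounded in this norm independently of $\eps$. Multiplication is uniformly bounded too, and $\|e\|=O(\eps^{2/3})$.

For a symmetric matrix function $a$ put $\xi_i=P(\sum_ja_{ij}\hat\omega_j)$. The triple $\omega_\eps=\hat\omega+\xi$ is hyperk\"ahler with volume form $\upsilon$ if
\[
2a=-e-ae-ea-\big(\xi_i\wedge\xi_j/2\upsilon\big)_{ij}.
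\]
The contraction principle gives a solution with $\|\xi\|=O(\eps^{2/3})$.

The equations $d\xi=0$ and $\xi^+=a\hat\omega$ are elliptic for small $\xi$, so $\xi$ is smooth. Away from the gluing region they give $(d+d^*)\xi=O(|\xi||\nabla\xi|)$, with $|\xi|$ uniformly small. Apply $W^{1,p}$ and then Schauder estimates at scale $r$. They give $\xi=O'(V^{-1/2})$ and, on compact sets, $\xi\to0$ smoothly. The remaining claims hold because $\xi$ has zero periods and the volume form is $\upsilon$.
\end{proof}

Applying \cite{SZ} to $\omega_\eps$, we see that $X$ is asymptotic to one of the six models.

\subsection{The harmonic flow}\label{subsec:flow}

Let $(X,\omega)$ be a smooth instanton. Let $p(t)$ be a polygonal path in $\cA$ of unit speed with $p(0)=[\omega]$. The \emph{flow along $p$} is the solution of
\begin{equation}\label{flow}
\partial_t\omega_i(t)=\eta_i:=\eta_{\omega(t)}(\dot p_i(t)),\qquad\omega(0)=\omega,
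\end{equation}
for which $\omega(t)-\omega$ is a piecewise $C^1$ path in every $\cE^k$.

\begin{lem}\label{short}
The flow exists for a short time and is unique. It consists of gravitational instantons with periods $p(t)$ and a common volume form, and $\|\eta\|_{L^2}=1$.
\end{lem}

\begin{proof}
Let $\xi$ be a closed triple that is small in $\cE^1$. The form $\eta=\zeta+P\phi$ is anti-self-dual for $\omega+\xi$ exactly when
\[
\phi\wedge\omega_j+P\phi\wedge\xi_j=-\zeta\wedge(\omega_j+\xi_j),\qquad j=1,2,3.
\]
A Neumann series gives a unique solution $\phi\in\cE^1$, analytic in $\xi$. Since $\cB$ does not change, \eqref{flow} is an ordinary differential equation in $\cE^1$, and Picard's theorem applies.

When $\|\xi\|_{\cE^{k-1}}$ is bounded, Schauder estimates bound $\|\eta\|_{\cE^k}$ linearly in $1+\|\xi\|_{\cE^k}$. By induction, the Picard iterates are bounded in every $\cE^k$ on one time interval. Finally, $\eta_i\wedge\omega_j(t)=0$, so $\omega_i(t)\wedge\omega_j(t)$ is constant in $t$. The curvature stays in $L^2$ because $\eta=O'(V^{-1/2})$.
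\end{proof}

By uniqueness, an isomorphism at any one time identifies the corresponding flows at all times.

\section{Surjectivity of the period maps}\label{sec:surj}

\subsection{A priori estimates}\label{subsec:estimates}

Let $g_t$ be the metric of $\omega(t)$. Its derivative is linear in $\eta$ with parallel coefficients, so
\begin{equation}\label{evol}
|\partial_tg|\leq C|\eta|,\qquad \big|\partial_t|\Rm|\big|\leq C\big(|\nabla^2\eta|+|\Rm||\eta|\big).
\end{equation}
The next lemma says that a regular ball stays regular for a definite time, whatever happens outside it. Averaging the distortion of distances in this way is familiar from Kapovitch--Wilking \cite{KW}.

\begin{lem}\label{pseudo}
For every $\nu>0$ there is $\delta>0$ with the following property. Suppose that $\eta$ has $L^2$ norm at most $\lambda$ on every $g_t$-ball of radius $3s$. Suppose that at time $t_0$ we have $|\Rm|\leq s^{-2}$ on $B(x,s)$ and $\Vol B(x,s)\geq\nu s^4$. Then, whenever $\lambda|t-t_0|\leq\delta s^2$ and the flow is defined,
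\[
|\Rm|\leq(\delta s)^{-2}\ \text{on }B_t(x,\delta s),\qquad \Vol B_t(x,\delta s)\geq(\delta s)^4 .
\]
Consequently $|\nabla^k\eta|(x,t)\leq C(k,\nu)\lambda s^{-2-k}$.
\end{lem}

\begin{proof}
Let $\theta>0$ be a small universal constant and let $w=\pi^2/2$. The hypotheses bound the injectivity radius at $x$ from below. After shrinking $s$ and rescaling, we may assume that $s=\lambda=1$, $t_0=0$, and that $S=B_0(x,1)$ has volume at least $w-\theta$. For $y,z\in S$ and small $\tau$, put
\[
e(y,z)=\sup_{|t|\leq\tau}\min\{1,(d_t(y,z)-d_0(y,z))_+\}.
\]
Let $\gamma_t$ be a minimizing $g_t$-geodesic from $y$ to $z$. Since $d_0(y,z)\leq2$,
\[
e(y,z)\leq C\int_{-\tau}^{\tau}\mathbf 1_{\{d_t(y,z)\leq3\}}\int_{\gamma_t}|\eta|\,d\ell\,dt .
\]

We integrate this over $S\times S$, using the common volume form, as in the segment inequality of \cite{ChCo}. Fix $t$ and $y$, and consider the half of $\gamma_t$ nearer to $z$. By Bishop--Gromov comparison, its contribution integrated over $z\in B_t(y,3)$ is at most $C\int_{B_t(y,3)}|\eta|\leq C$. The other half is symmetric. Hence $\int_{S\times S}e\leq C\tau$.

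So there is $y\in B_0(x,\theta)$ for which $\{z\in S:e(y,z)\geq\theta\}$ has volume at most $C\tau\theta^{-5}$. This is less than $\theta$ for small $\tau$. Thus
\[
\Vol B_t(y,1+2\theta)\geq w-2\theta\qquad\text{for all }|t|\leq\tau .
\]
By Anderson's regularity theorem for Ricci-flat balls of almost Euclidean volume \cite{An2}, $B_t(y,c)$ has bounded curvature and injectivity radius bounded below. The constants, including $c$, are independent of the small number $\theta$.

By \eqref{schauder}, $|\eta|\leq C$ on $B_t(y,c/2)$. While the $g_0$-geodesic from $y$ to $x$ remains in this ball, its $g_t$-length is at most $\theta e^{C\tau}<c/4$. It therefore never leaves, and the lemma follows.
\end{proof}

\begin{prop}\label{end}
Given $(X,\omega)$ and $T>0$, there are $R$ and $C_k$ such that every flow from $\omega$ of length at most $T$ satisfies
\[
\tfrac12g_0\leq g_t\leq2g_0,\qquad|\nabla^k(\omega(t)-\omega)|\leq C_kr^{-k}V^{-1/2}\qquad\text{on }\{r\geq3R\}.
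\]
\end{prop}

\begin{proof}
Here $r$ and $V$ refer to $g_0$. We have $|\Rm_0|\leq Ar^{-2}$ for some $A$. In all six models the injectivity radius is at least $cr^{-1/3}$. For large $R$ put
\[
s=R^{-1/3},\qquad\rho(x,t)=r(x)-R-Rt/T .
\]
We show by continuity in $t$ that on the shrinking region $\{\rho\geq0\}$,
\begin{equation}\label{boot}
\tfrac12g_0\leq g_t\leq2g_0,\qquad|\Rm_t|\leq2A(\rho+s)^{-2}.
\end{equation}
Assume this up to some time. We claim that, up to that time,
\begin{equation}\label{vel}
(\rho+s)^k|\nabla^k\eta|\leq C_kF,\qquad F=R^{2/3}(\rho+s)^{-3/4}+R^{-1/2},
\end{equation}
with constants independent of $R$.

Suppose first that $\rho\geq s$. Then $B_0(x,\rho/8)\subset B_t(x,\rho/4)\subset B_0(x,\rho/2)$, so \eqref{schauder} gives
\begin{equation}\label{vel2}
\rho^k|\nabla^k\eta|\leq C_k\Vol B_0(x,\rho)^{-1/2}.
\end{equation}
If $r\geq3R$, then $\rho\geq r/3$ and this volume is at least $cV\geq c'R$. If $r\leq3R$, we have two lower bounds for it. Packing balls of radius $s$ along a ray gives $c\rho s^3$. Volume comparison and \eqref{basic} give $c(\rho/R)^4R$. Hence
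\[
\Vol B_0(x,\rho)\geq c(\rho/R)^{5/6}(\rho^4/R^3)^{1/6}=c\rho^{3/2}R^{-4/3},
\]
and \eqref{vel} follows.

Suppose next that $0\leq\rho\leq s$. Let $t_0$ be the time at which $\rho(x,t_0)=s$, or $t_0=0$ if $\rho(x,0)\leq s$. At time $t_0$ the geometry near $x$ is bounded and non-collapsed at scale $s$. Moreover $t-t_0\leq sT/R=o(s^2)$. Lemma~\ref{pseudo} gives $s^k|\nabla^k\eta|\leq C_kR^{2/3}$, which again implies \eqref{vel}.

At a fixed point, $\rho$ decreases with speed $R/T$. Therefore
\[
\int_0^tF\,dt'\leq C\tfrac TR\,R^{2/3}R^{1/4}+TR^{-1/2}\leq CTR^{-1/12}.
\]
Integrate \eqref{evol}, using that $\rho$ decreases and $\rho+s\leq r$. This gives \eqref{boot} with the factors $2$ replaced by $1+O(R^{-1/12})$. For large $R$ the continuity argument closes.

On $\{r\geq3R\}$, \eqref{vel2} now reads $|\nabla^k\eta|\leq C_kr^{-k}V^{-1/2}$. Integration in $t$ and induction on $k$ give the stated bounds for the fixed connection of $g_0$.
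\end{proof}

\subsection{Compactness and surjectivity}\label{subsec:compact}

We use a standard diameter bound. Let $U$ be a compact domain in a complete Ricci-flat $4$-manifold, with $\emptyset\neq\partial U\subset B(y,\ell)$. Then
\begin{equation}\label{diam}
d(x,y)\leq C\ell\Big(1+\frac{\Vol U}{\Vol B(y,\ell)}\Big)\qquad\text{for }x\in U .
\end{equation}
Indeed, let $d=d(x,y)\geq2\ell$. Then $B(x,d-\ell)\subset U$, and $B(y,\ell)$ lies in $B(x,d+\ell)\setminus B(x,d-\ell)$. By Bishop--Gromov comparison this annulus has volume at most $C(\ell/d)\Vol U$.

\begin{lem}\label{fill}
Suppose that smooth instantons $(X_j,\omega_j)$ converge to an orbifold $(X,\omega)$. Let $K\subset\tilde X$ be a compact domain whose interior contains the exceptional set. For large $j$, the comparison maps defined outside small balls about the singular points extend to embeddings $\iota_j\colon K\to X_j$. Moreover $\iota_j^*[\omega_j]\to[\omega]|_K$.
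\end{lem}

\begin{proof}
Take a small sphere $S^3/\Delta$ in a Darboux chart at a singular point, where $\Delta\subset\mathrm{SU}(2)$. Its image bounds a compact domain $U_j\subset X_j$. Since $\mathrm H^2(S^3/\Delta,\R)=0$, the forms $\omega_j$ have primitives $\gamma_j$ near the sphere that converge to radial primitives of $\omega$. By Gray stability, $U_j$ is a strong symplectic filling of the standard contact link. It is minimal because $c_1=0$.

By Ohta--Ono \cite{OO}, every such filling is diffeomorphic to the minimal resolution. By McCullough \cite{Mc}, every diffeomorphism of $S^3/\Delta$ is isotopic to an isometry. If it preserves orientation, it is then isotopic to an element of $\mathrm{SU}(2)$ normalizing $\Delta$, and so extends over the resolution. This gives $\iota_j$.

For each component of the triple, the square of its class on $U_j$ is
\[
2\Vol U_j-\int_{\partial U_j}\gamma_j\wedge d\gamma_j .
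\]
This tends to zero by volume convergence and Stokes' theorem on $X$. The intersection form of $U_j$ is definite, so the periods on $U_j$ tend to zero. The rest of $\mathrm H_2(K,\R)$ is carried by the region of smooth convergence.
\end{proof}

\begin{prop}\label{compact}
Let $\omega_j$ be obtained from $(X,\omega)$ by flows of bounded length, with periods $p_j\to p$. A subsequence converges to an orbifold instanton $(X',\omega')$. For large $j$ there are diffeomorphisms $\mu_j\colon X\to\tilde X'$ such that
\[
\mu_j^*[\omega']=p,\qquad\mu_j^*\omega'-\omega=O'(V^{-1/2}),
\]
and $(\mu_j)_*\omega_j\to\omega'$ in $C^\infty_{\mathrm{loc}}$ off the exceptional set.
\end{prop}

\begin{proof}
Let $K$ be a smooth compact domain whose interior contains $\{r\leq3R\}$. By Proposition~\ref{end}, a subsequence converges smoothly on $\{r>3R\}$ to a triple $\omega+O'(V^{-1/2})$.

The volume of $K$ is constant, so its diameter is bounded by \eqref{diam}. In particular there is no collapsing on $K$. The Chern--Gauss--Bonnet formula bounds $\int_K|\Rm|^2$. By orbifold compactness \cite{An1,BKN,Ti}, a subsequence converges to an orbifold, smoothly away from its finitely many singular points. The parallel triples pass to the limit.

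On the end we may use the identity as comparison map. Lemma~\ref{fill}, applied with slowly shrinking balls, gives diffeomorphisms $\mu_j$ that all agree near infinity. It also gives $(\mu_j)_*p_j\to[\omega']$. The differences vanish on the radical, and $\mu_j$ preserves the norm of such classes. Hence $q_j=\mu_j^*[\omega']$ tends to $p$. The $q_j$ lie in one orbit of $G$, so $q_j=p$ for large $j$.
\end{proof}

\begin{prop}\label{long}
If $p(t)\in\cA^\circ$ for $t>0$, the flow exists along the whole path.
\end{prop}

\begin{proof}
Suppose that it exists on $[0,T)$, and apply Proposition~\ref{compact} to times $t_j\to T$. An exceptional curve of the limit would give an element of $R_{p(T)}$, so the limit is smooth. Thus $K$ has uniformly bounded geometry at the times $t_j$. By Lemma~\ref{pseudo}, the same holds on $[t_j,T)$ for large $j$. Together with Proposition~\ref{end}, this bounds $\eta$ in every $\cE^k$. So $\omega(t)$ converges as $t\to T$, and Lemma~\ref{short} continues the flow.
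\end{proof}

\begin{thm}\label{surj}
Every orbifold instanton $(X,\omega)$ has one of the six types of ends. For every $p\in\cA$ there are an orbifold instanton $(X',\omega')$ and a diffeomorphism $\mu\colon\tilde X\to\tilde X'$ with $\mu^*[\omega']=p$ and $\mu^*\omega'-\omega=O'(V^{-1/2})$. If $p\in\cA^\circ$, then $X'$ is smooth.
\end{thm}

\begin{proof}
The first claim was proved in \S\ref{subsec:desing}. By Proposition~\ref{desing} we may assume that $X$ is smooth. Choose $p_j\to p$ in $\cA^\circ$. Flow to $p_j$ along paths of bounded length that avoid the walls for $t>0$, and apply Proposition~\ref{compact}. A singular point of $X'$ gives an element of $R_p$.
\end{proof}

For $\ALG$ and $\ALG^*$, $V$ is comparable to $r^2$. So the flow and the desingularization preserve markings, and we have proved existence in Theorem~\ref{main}(1).

\section{Moduli spaces of orbifold gravitational instantons}

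We return to a model end $\fE$ of type $\ALH^*$, $\ALG$ or $\ALG^*$.

\subsection{The Torelli theorem}\label{subsec:torelli}

\begin{prop}\label{smooth}
Smooth marked instantons with end $\fE$ and the same periods are isomorphic as marked instantons.
\end{prop}

\begin{proof}
For $\ALG$ and $\ALG^*$ with $b=0$, combine Lemma~\ref{normal} with Theorem~\ref{known}(c). For $b\neq0$ see Appendix~\ref{app}.

For $\ALH^*$, flow both triples along one path to a point $q\in\cA^\circ$ with trivial stabilizer in $G$. Theorem~\ref{known}(c) gives an isomorphism there. Its action on $\Lambda$ preserves $q$, which is injective on $\Lambda_0$. The action therefore lies in $G$, and so is trivial. Flowing back, the same map identifies the original triples.
\end{proof}

In particular, for $p\in\cA^\circ$ the instanton $X_p$ is obtained from $X_\fr$ by a flow of length at most $2|p-[\omega_\fr]|$.

\begin{proof}[Proof of uniqueness in Theorem \ref{main}(1)]
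Let $X$ and $X'$ be marked orbifolds with periods $p$. If $p\in\cA^\circ$, both are smooth and Proposition~\ref{smooth} applies. Otherwise both are singular, by Theorem~\ref{known}(d).

Their desingularizations $\omega_\eps$ and $\omega'_\eps$ have periods $p_\eps,p'_\eps\in\cA^\circ$ tending to $p$. Flow $\omega_\eps$ to a triple $\omega''_\eps$ with periods $p'_\eps$, along a path whose length tends to zero. By Lemma~\ref{pseudo}, $\omega''_\eps$ still converges smoothly to $\omega$ on compact subsets of the regular part of $X$.

The flow does not change the volume form. By \eqref{diam}, the preimage of an $\ell$-ball about a singular point has diameter at most $C\ell$ for small $\eps$. Hence $(\tilde X,\omega''_\eps)\to X$. Likewise $(\tilde X',\omega'_\eps)\to X'$.

Proposition~\ref{smooth} gives marked isomorphisms $f_\eps\colon(\tilde X,\omega''_\eps)\to(\tilde X',\omega'_\eps)$. The image of an exceptional curve cannot lie in the end of $\tilde X'$, because the intersection form vanishes there. So $f_\eps$ moves base points a bounded distance. A subsequence converges to an isometry $f\colon X\to X'$. The convergence is smooth on the regular part, so $f$ preserves the triples.

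Let $\tilde f$ be the lift of $f$ to the resolutions. For small $\eps$, the map $\tilde f^{-1}f_\eps$ is $C^1$ close to the identity on a large compact set with small neighbourhoods of the exceptional set removed. It therefore preserves each exceptional lattice and fixes their common orthogonal complement. It also acts trivially on each discriminant group, which is the first homology of the link. An isometry of an ADE lattice that is trivial on the discriminant group lies in the Weyl group. So $f$ is a marked isomorphism.
\end{proof}

Uniqueness and Proposition~\ref{compact} show that $X_{p_j}\to X_p$ whenever $p_j\to p$ and $p_j\in\cA^\circ$. A diagonal argument removes the last restriction. Thus $p\mapsto X_p$ is continuous on $\cA$.

\begin{proof}[Proof of Theorem \ref{main}(2)]
The roots in the lattice spanned by the exceptional curves belong to $R_p$. We prove the converse.

Given $\delta\in R_p$, choose $q_j\to p$ with $R_{q_j}=\{\pm\delta\}$. By Theorem~\ref{known}(d), $X_{q_j}$ is singular, so $\pm\delta$ is the class of an exceptional curve. Desingularizing, we find $p_j\to p$ in $\cA^\circ$ such that $\delta$ is represented in $X_{p_j}$ by a sphere whose diameter tends to zero.

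Map these spheres to $\tilde X_p$ by the markings of Proposition~\ref{compact}. Since $\delta^2\neq0$, they lie neither in the end nor in a small regular ball. So for large $j$ they lie in a small neighbourhood of the exceptional set, and $\delta$ is in the exceptional lattice.
\end{proof}

\subsection{Monodromy}\label{subsec:mono}

The markings of $X_\fr$ itself form a group, which acts transitively on the markings of any orbifold. Let $\Gamma\subset G$ be its image. By Lemma~\ref{markings} and Theorem~\ref{main}(1), the map $\cA/\Gamma\to\fM(\fE)$ is a bijection.

\begin{prop}\label{mono}
The group $\Gamma$ is the preimage of $\sW'$ in $G$. Hence $\cA/\Gamma=\Hom(\bL,\R^3/L)/\sW'$.
\end{prop}

\begin{proof}
\emph{Reflections.} The last proof shows that each root is represented by an embedded sphere. The Dehn twist in this sphere has compact support and induces the reflection.

\emph{Translations.} For $\ALH^*$, consider the family over $\mathcal T$ in Lemma~\ref{markings}. Its monodromy is trivial on $\Lambda_0$ and on $\bL$. Modulo $L$, the periods of $\Omega$ are given by restricting line bundles to $D$ \cite[Appendix A]{LL}. The resulting map $\mathcal T\to\Hom(\bL,\Pic^0D)$ is onto on fundamental groups, because $\bL$ is primitive in the Picard lattice of the blow-up. So the monodromy is all of $\Hom(\bL,\Lambda_0)$.

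For $\ALG$ and $\ALG^*$, $\Lambda$ is the orthogonal complement of the components of $D$ in $\Pic Y$, and $\Lambda_0=\Z[D]$. Let $S_0$ be the zero section. Translation by a section $S$ acts on $\Lambda$ by
\[
x\mapsto x-\big(x\cdot(S-S_0)\big)[D].
\]
By unimodularity, every functional on $\bL$ is given by a divisor of degree zero on the fibres. By Abel's theorem, such a divisor is equivalent to some $S-S_0$ modulo fibre components. Choose the instanton so that $[\Omega]$ vanishes on no root. Then all fibres other than $D$ are irreducible, so fibre components are orthogonal to $\Lambda$. Lemma~\ref{extend} now gives $\Hom(\bL,\Lambda_0)\subset\Gamma$.

\emph{The image in $\mathrm O(\bL)$.} We may assume that $\mathrm O(\bL)\neq\sW$. In these cases $\mathrm H_1(X_\fr,\Z)=0$, so the discriminant group of $\bL$ is the torsion subgroup of $\mathrm H_1(N,\Z)$. For each of our lattices, $\sW$ is the kernel of the action of $\mathrm O(\bL)$ on the discriminant group. Let $f$ be a marking of $X_\fr$.

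For $\ALH^*$, $\pi_1(N)$ is a Heisenberg group, and its centre generates the torsion of $\mathrm H_1(N,\Z)$. The map $f$ is trivial on $\mathrm H_2(N,\R)\cong \mathrm H^1(N,\R)$, hence on the centre. So it acts through $\sW$.

For $\ALG$ and $\ALG^*$ the torsion is $\operatorname{coker}(M-1)$. Up to a constant, the function $Z_k$ in \eqref{sf} is the integral of $\Omega$ over a cylinder joining a fixed $\theta_k$-circle to a variable one. The map $f$ changes $\Omega$ by $O(r^{-1})$, and the fibres have diameter $O(\log r)$. So on each sector, for every $\eps>0$,
\[
(Z_1,Z_2)\circ f=Q(Z_1,Z_2)+O(r^\eps),
\]
where $Q\in\mathrm{SL}(2,\Z)$ records the action of $f$ on the fibre lattice.

For $\ALG^*$ we have $|Z_2|\gg|Z_1|$, which forces $u\circ f=\pm u+O(r^\eps)$. After a deck transformation, $\log u\circ f=\log u+o(1)$, and then $Q=1$. Thus $f$ acts by a power of $M$, which is trivial on $\operatorname{coker}(M-1)$.

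For $\ALG$ the formula forces $Q\in\Aut(E)$. More precisely, $Z\circ f=e^{i\varphi}Z+O(r^\eps)$ and $W\circ f=e^{-i\varphi}W+O(r^\eps)$. If $b\neq0$, then $e^{i\varphi/\beta}=1$, so $Q$ is again a power of $M$. If $b=0$, the group $\Aut(E)/\langle M\rangle$ is trivial except for the types $\mathrm{IV}$, $\mathrm{IV}^*$ and $\mathrm I_0^*$. In the first two cases it is generated by $-1$, which is realized by Lemma~\ref{extend}. In the third it is realized by automorphisms of the flat orbifold $(\C\times E)/\{\pm1\}$.
\end{proof}

\subsection{The topology of the moduli space}\label{subsec:homeo}

\begin{proof}[Proof of Theorem \ref{main}(3)]
It remains to show that $X_{p_j}\to X_p$ implies $p_j\to p$ in $\cA/\Gamma$. By continuity we may assume $p_j\in\cA^\circ$.

Apply Lemma~\ref{fill} to a compact deformation retract of $\tilde X_p$. This gives maps $\gamma_j\colon\Lambda\to\Lambda$ that preserve the intersection form and satisfy $p_j\circ\gamma_j\to p$. They preserve $\Lambda_0$, since it is the set of isotropic vectors. As $L$ is discrete, they are the identity on $\Lambda_0$ for large $j$. An isometric embedding of the definite lattice $\bL$ in itself is onto, so $\gamma_j\in G$.

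By Proposition~\ref{mono}, $\Gamma$ has finite index in $G$. Hence $(p_j)$ is bounded modulo $\Gamma$. Let $q$ be any limit point, so that a subsequence of $X_{p_j}$ converges to $X_q$. The ends of the $X_{p_j}$ satisfy $|\Rm|\leq Cr^{-2}$ uniformly, and $X_p$ is not a flat manifold. So the base points that give the limit $X_p$ stay at bounded distance from those that give $X_q$. Thus $X_q\cong X_p$ and $q\in\Gamma p$.
\end{proof}

\begin{rk}
The $L^2$ metric on the smooth locus of $\fM(\fE)$ measures a deformation by the norm of its harmonic triple. By \eqref{norm}, it is the flat metric induced from $\cA$. So $\fM(\fE)$ is also the $L^2$ completion of the moduli space of smooth gravitational instantons.
\end{rk}

\appendix

\section{Torelli theorem for slowly decaying $\ALG$ ends}\label{app}

We prove Proposition~\ref{smooth} for $\beta>1/2$ and $b\neq0$. The smooth instantons in question were described in \cite{CC3,CV}; see also \cite{Cao}. We need a marked uniqueness statement, which we obtain by flowing $b$ to zero.

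The derivative $\partial_t\omega^{tb}$ has first component zero. Its other components are given by $\dot\Omega=d(\dot Z\,dv+\dot W\,d\bar v)$, and this primitive is $O'(r^m)$. The derivative is anti-self-dual for $\omega^{tb}$. Indeed, $\dot\Omega\wedge\omega_1=\dot\Omega\wedge\Omega=0$ by differentiating the hyperk\"ahler identities. Also $\dot\Omega\wedge\bar\Omega=0$, because $\partial_t(|Z|^2-m|W|^2)=0$ makes $\dot Z\,d\bar Z-\dot W\,d\bar W$ closed.

Cut off the primitive between $r=3R$ and $r=4R$. This gives an exact triple $\psi$ that equals $\partial_t\omega^{tb}$ near infinity. A \emph{$b$-flow} is a solution of
\[
\partial_t\omega(t)=\eta:=\psi-P_t\psi^+,\qquad0\leq t\leq1,
\]
for which $\omega(t)-\omega^{tb}$ is a $C^1$ path in every $\cE^k$. Here $\omega^{tb}$ is extended arbitrarily over the compact part. Near infinity $\psi_i\wedge\omega_j(t)=\psi_i\wedge(\omega_j(t)-\omega_j^{tb})$, so $\psi^+\in\cE^k$. Changing the cutoff changes $\psi$ by an element of $\cB$, so $\eta$ does not depend on $R$. The proof of Lemma~\ref{short} gives short-time existence and uniqueness. The periods and the volume form are constant.

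\begin{lem}
A $b$-flow with periods in $\cA^\circ$ exists on all of $[0,1]$, from any initial time.
\end{lem}

\begin{proof}
We repeat the proof of Proposition~\ref{end} with $s=1$. While \eqref{boot} holds, the function $y(t)=\|\omega(t)-\omega^{tb}\|_{L^2(r\geq3R)}$ satisfies
\[
\|\eta-\psi\|_{L^2}=\sqrt2\,\|\psi^+\|_{L^2}\leq C(R^m+y),\qquad|y'|\leq C(R^m+y).
\]
By Gronwall's inequality, $\|\eta-\psi\|_{L^2}\leq CR^m$. Also $|\psi|\leq Cr^{m-1}$.

An $\ALG$ space has injectivity radius bounded below, and $\Vol B(x,\rho)\geq c\rho^2$ for $1\leq\rho\leq r$. Lemma~\ref{pseudo} applies with $\lambda=CR^m$ over times of order $1/R$. We obtain \eqref{vel} with $F=R^m(\rho+1)^{-1}+R^{m-1}$. The time integral of $F$ is $O(R^{m-1}\log R)$, so \eqref{boot} persists for large $R$. Moreover $\eta=O'(r^{m-1})$ uniformly on the end. The proofs of Propositions~\ref{compact} and~\ref{long} now apply.
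\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth} for $b\neq0$]
By Lemma~\ref{normal}, we may assume that both triples are $\omega^b+O'(r^{-2})$ in one chart on $X_\fr$. They are then the values at $t=1$ of $b$-flows $\omega(t)$ and $\omega'(t)$. By interpolation between the $L^2$ and $C^k$ bounds, $\omega(0)$ and $\omega'(0)$ are $\omega^{\mathrm{mod}}+O'(r^{-1+\eps})$ for every $\eps>0$. Lemma~\ref{normal} and Theorem~\ref{known}(c) give a map $f$, trivial on $\Lambda$, with $f^*\omega'(0)=\omega(0)$.

In flat coordinates $\nabla df=O'(r^{-2+\eps})$. So $f$ differs by $O'(r^\eps)$ from a map \eqref{aut}, say with angle $\varphi$. Since $f$ is trivial on the discriminant group, $e^{i\varphi}$ is a power of $M$, as in \S\ref{subsec:mono}. After a deck transformation we have $\varphi\in2\pi\Z$.

We claim that $\omega(0)$ has an automorphism with angle $2\pi$ that is trivial on $\Lambda$. Such automorphisms persist under the flow \eqref{flow}, so we may assume that $[\Omega]=0$. Then $(\omega_1,e^{i\vartheta}\Omega)$ has the same periods as $(\omega_1,\Omega)$. After the isotopy $u\mapsto e^{-i\vartheta}u$ it also has the same end. So the two triples are isomorphic, by the case $b=0$.

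The Lie group of isometries that preserve $\omega_1$ therefore maps onto the circle of phases of $\Omega$. It contains a one-parameter group $f_\vartheta$ with $f_\vartheta^*\Omega=e^{i\vartheta}\Omega$. By continuity, $f_\vartheta$ is trivial on $\Lambda$ and on the fibre lattice, so its linear part at infinity is $(u,v)\mapsto(e^{i\vartheta}u,v)$. The map $f_{2\pi}$ proves the claim.

Composing $f$ with a power of this automorphism, we arrange $\varphi=0$. Then $f^*$ changes $\omega^{tb}-\omega^{\mathrm{mod}}$ by $O'(r^{m-2+\eps})$, which lies in every $\cE^k$. Hence $f^*\omega'(t)$ is a $b$-flow starting at $\omega(0)$. By uniqueness, $f^*\omega'(1)=\omega(1)$.
\end{proof}

\end{document}
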